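\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\pram}{\ensuremath{\mathsf{PRAM}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\td}{\tilde{d}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Approximating the Traveling Salesman Problem in Minor-Free Networks\\
in Near-Diameter Time via Short Cycle Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The traveling salesman problem (TSP) has sequential approximation schemes on weighted planar graphs and on weighted graphs excluding a fixed minor. On the same graphs, minimum spanning tree, minimum cut, and approximate shortest paths can be solved in $\tO(D)$ rounds in the \congest{} model, where $D$ is the hop diameter. It has remained open whether TSP has an approximation scheme with this round complexity. To our knowledge, the best ratio was $2$, even for planar networks.

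We show that a $(1+\eps)$-approximate tour of any weighted network excluding a fixed minor can be computed in $2^{\poly(1/\eps)}\cdot\tO(D)$ rounds with high probability. For fixed $\eps$ this is optimal up to polylogarithmic factors. The algorithm also applies to minimum-weight $k$-edge-connected spanning multi-subgraphs, and it runs in near-linear work and polylogarithmic depth on a \pram. As a subroutine, we construct $(1+\eps)$-spanners of constant lightness in $\tO(D)$ rounds.

Our main tool reduces a minor-free graph to a single vertex in $O(\log n)$ steps. Each step contracts some edges and replaces subgraphs of constant size by single edges, and the contracted edges carry an arbitrarily small constant fraction of the total weight. The analysis charges the contractions to a short cycle basis. It uses neither an embedding nor the graph minor structure theorem.
\end{abstract}

\newpage
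\tableofcontents
\newpage

\section{Introduction}

In the \congest{} model, a network is a connected graph $G=(V,E)$ with a processor at each of its $n$ vertices. Time is divided into rounds, and in one round $O(\log n)$ bits can cross each edge in each direction. A vertex starts out knowing its identifier and the weights of its incident edges, and it has to learn its own part of the solution. For global problems, the hop diameter $D$ of $G$ is a lower bound on the number of rounds, and the goal is to come close to it.

Ghaffari and Haeupler~\cite{GH16} showed that this goal can be met for minimum spanning tree in planar networks. Algorithms taking $\tO(D)$ rounds are now known in all networks excluding a fixed minor for minimum spanning tree~\cite{GH21}, minimum cut~\cite{GZ22}, and $(1+\eps)$-approximate shortest paths~\cite{RGHZL22}. All of these problems are solvable in polynomial time. In sequential computing, a main attraction of planar and minor-free graphs is that \emph{NP-hard} problems have approximation schemes on them. Such schemes have been obtained in the \congest{} model for problems with local constraints, such as maximum independent set~\cite{CS22,Cha23}. For the best-known problem with a global constraint, the traveling salesman problem, we know of no distributed approximation scheme that runs in $\tO(D)$ rounds, even for planar networks.

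\paragraph{Our Contribution}
We give such a scheme for all weighted networks excluding a fixed minor. The sequential schemes of Klein~\cite{Kle08} and of Demaine, Hajiaghayi, and Kawarabayashi~\cite{DHK11} first compute a light spanner and then contract a cheap set of edges so that the treewidth becomes bounded. For minor-free graphs, the spanner of~\cite{BLW17} is built greedily, one edge at a time, and the contraction step of~\cite{DHK11} rests on the structure theorem of Robertson and Seymour. We replace both steps by procedures that need only polylogarithmically many aggregations and approximate shortest path computations.

\paragraph{Notation}
The network $G$ is $K_h$-minor-free for a fixed $h$, and hidden constants may depend on $h$. Edge weights $w(e)$, also called lengths, are positive integers bounded by $\poly(n)$. We write $w(A)$ for the total weight of an edge set or subgraph $A$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$, and \emph{with high probability} (w.h.p.) means that the failure probability is $n^{-c}$ for any desired constant $c$.

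\subsection{Our Results}

\paragraph{Traveling Salesman}
TSP asks for a shortest closed walk that visits every vertex of $G$. Equivalently, a \emph{tour} is a choice of multiplicities $x(e)\in\{0,1,2\}$ that forms a connected spanning multigraph with even degrees, and its cost is $\sum_e x(e)w(e)$. In the \congest{} model, each vertex outputs the multiplicities of its incident edges.

Sequential approximation schemes were found for unweighted planar graphs~\cite{GKP95}, then for weighted planar graphs~\cite{AGKKW98,Kle08}, and then for weighted minor-free graphs~\cite{DHK11,BLW17}. In $\tO(D)$ rounds, doubling a minimum spanning tree~\cite{GH16,GH21} gives ratio $2$, and we are not aware of any better bound.

\begin{theorem}\label{thm:tsp}
For every $0<\eps<1$, there is a \congest{} algorithm that w.h.p.\ finds a $(1+\eps)$-approximate tour of a weighted $K_h$-minor-free network in $2^{\poly(1/\eps)}\cdot\tO(D)$ rounds.
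\end{theorem}

The exponent of $\log n$ does not depend on $\eps$ or $h$. The factor $D$ is necessary. On a long cycle, all multiplicities of a tour have the same parity. A $3/2$-approximate tour has odd multiplicities if all weights are $1$, and even multiplicities if one weight is changed to $n^2$. The vertex opposite to that edge needs $\Omega(D)$ rounds to tell the two inputs apart.

\paragraph{Edge Connectivity}
The minimum-weight $k$-edge-connected spanning multi-subgraph problem ($k$-ECSM) asks for the cheapest multiplicities $x(e)\in\{0,\dots,k\}$ that give every cut a total multiplicity of at least $k$. Taking $k$ copies of a minimum spanning tree gives ratio $2$. For the harder variant with $k=2$ in which edges may not be repeated, Dory and Ghaffari~\cite{DG19} gave a $(5+\eps)$-approximation in $\tO(D+\sqrt n)$ rounds in general networks and an $O(\log n)$-approximation in $\tO(D)$ rounds in planar networks. Our result is for the variant with repetitions.

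\begin{theorem}\label{thm:ecsm}
For every fixed $k$ and every $0<\eps<1$, there is a \congest{} algorithm that w.h.p.\ finds a $(1+\eps)$-approximate $k$-ECSM of a weighted $K_h$-minor-free network in $2^{\poly(1/\eps)}\cdot\tO(D)$ rounds.
\end{theorem}

\paragraph{Parallel Algorithms}
For general metrics, Kindervater, Lenstra, and Shmoys~\cite{KLS89} gave a randomized parallel version of Christofides' heuristic that uses polynomially many processors. Koh, Weinstein, and Yingchareonthawornchai~\cite{KWY25} approximate the Held--Karp bound in near-linear work and polylogarithmic depth. We know of no earlier approximation scheme for TSP with these work and depth bounds, even for weighted planar graphs.

\begin{theorem}\label{thm:pram}
On weighted $K_h$-minor-free graphs, $(1+\eps)$-approximate solutions to TSP and to $k$-ECSM for fixed $k$ can be found w.h.p.\ on a \pram{} with $f(\eps)\cdot\tO(n)$ work and $f(\eps)\cdot\log^{O(1)}n$ depth, for a computable function $f$. For TSP the algorithm also lists the closed walk.
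\end{theorem}

\paragraph{Light Spanners}
A \emph{$(1+\eps)$-spanner} is a spanning subgraph that preserves all distances up to a factor $1+\eps$. Its \emph{lightness} is its weight divided by the weight of a minimum spanning tree. Spanners whose lightness does not depend on $n$ exist in planar graphs~\cite{ADDJS93} and in minor-free graphs~\cite{BLW17}. Elkin, Filtser, and Neiman~\cite{EFN20} constructed light spanners in the \congest{} model. For stretch $1+\eps$ they treat doubling graphs and obtain lightness $\eps^{-O(1)}\log n$. A logarithmic factor is too much for our application, because our running time is exponential in a power of the lightness.

\begin{theorem}\label{thm:spanner}
For every $0<\eps<1$, a $(1+\eps)$-spanner of lightness $O(\eps^{-4}\log(2/\eps))$ of a weighted $K_h$-minor-free network can be found w.h.p.\ in $\poly(1/\eps)\cdot\tO(D)$ \congest{} rounds, or with $\poly(1/\eps)\cdot\tO(n)$ work and $\poly(1/\eps,\log n)$ depth on a \pram.
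\end{theorem}

\subsection{Our Framework}

We shrink a graph $H$ by two operations. The first takes a subgraph that meets the rest of the graph in at most two vertices and replaces it by one edge or by nothing. The second contracts an edge, at a price equal to its length. Theorem~\ref{thm:reduction} shows that $O(\log n)$ parallel steps reduce a minor-free graph to one vertex at total price $O(\delta)\cdot w(H)$, while every replaced subgraph has $2^{O(1/\delta^2)}$ edges.

The difficulty is that we cannot pay a constant fraction of $w(H)$ in each of the $O(\log n)$ steps. We therefore fix a basis of the cycle space of total length $O(w(H))$, which is used only in the analysis. Each step works at a length scale $\rho$. It divides the graph into pieces of constant size, gathers each piece at a leader, and eliminates all cycles of length at most $\rho$. Apart from a term for the piece boundaries, the price of the step is charged to basis cycles of two kinds. A cycle that is eliminated pays a $\delta$ fraction of its length, and this happens only once. A cycle that is longer than $\rho$ pays $O(\rho/\delta)$. If the scales grow geometrically with a large ratio, the second charge is negligible unless some scale is just below the length of the cycle. A suitable shift of the scales makes this rare.

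\subsection{Applying Our Framework}

For TSP, a subgraph attached at two vertices interacts with the rest of a tour just as an edge used zero, one, or two times does. Three numbers therefore describe it exactly, and the first operation causes no error. Contracting an edge of length $\ell$ causes an error of at most $2\ell$. Hence the framework finds a tour with additive error $O(\delta)\cdot w(H)$, and the same holds for $k$-ECSM. We apply it to a spanner $H$ of constant lightness.

To build the spanner we imitate the greedy algorithm, one weight class at a time. Shortest path computations from random sources recognize the redundant edges wherever a ball contains few points of a fine net. Elsewhere we may keep redundant edges. We bound their weight by the decrease, from one scale to a larger one, of the one-dimensional Hausdorff content of a minimum spanning tree. These decreases telescope.

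\subsection{Related Work}

\paragraph{Distributed Algorithms in Minor-Free Networks}
Our algorithms communicate through low-congestion shortcuts~\cite{GH16,GH21}, using the minor-aggregation interface of~\cite{ZGYHS22,GZ22}. Senge~\cite{Sen26} gives recent results on exact shortest paths and flows in planar networks. Approximation schemes for local problems were given by Czygrinow, Ha\'n\'ckowiak, and Wawrzyniak~\cite{CHW08} with large messages, and by Chang and Su~\cite{CS22} and Chang~\cite{Cha23} with small messages. These schemes delete a few edges and solve the remaining clusters independently, which does not preserve connectivity or parity. From~\cite{CS22} we use the edge separator theorem for minor-free graphs and the method of gathering a cluster at a leader that processes it sequentially. Our division into pieces follows Levi and Ron~\cite{LR15}, who combine separators with the star merging of~\cite{CHW08}.

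\paragraph{Sequential and Parallel Techniques}
The outline of sparsifying, contracting, solving, and lifting is due to Klein~\cite{Kle08}, and the shifting argument goes back to Baker~\cite{Bak94}. Bodlaender and Hagerup~\cite{BH98} replace subgraphs with small boundary in parallel in graphs of bounded treewidth. Lemma~\ref{lem:basis} is Rizzi's argument~\cite{Riz09} for short cycle bases, applied to minor-free graphs. Lemma~\ref{lem:piece} builds on the principle that minimal cuts are coarsely connected when short cycles generate the cycle space~\cite{BB99,Tim07}. Approximating the greedy spanner with the help of clusters is an idea of Das and Narasimhan~\cite{DN97}. Our use of Hausdorff content plays the role of the cluster credits in~\cite{BLW17}.

\subsection{Organization}

Section~\ref{sec:reduction} develops the reduction framework. Section~\ref{sec:applications} derives Theorems~\ref{thm:tsp}, \ref{thm:ecsm}, and~\ref{thm:pram} from the framework and Theorem~\ref{thm:spanner}. Section~\ref{sec:spanner} proves Theorem~\ref{thm:spanner}.

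\section{Graph Reduction}\label{sec:reduction}

Graphs in this section may have loops and parallel edges. The graph $\Gamma/F$ is obtained from $\Gamma$ by identifying the ends of each edge of $F$ and deleting $F$. All other edges are kept, with their lengths.

\paragraph{Minor-Free Graphs}
There are positive integers $\alpha$, $g$, and $\gamma$, depending only on $h$ and with $g\ge2$, for which every $K_h$-minor-free graph $\Gamma$ has the following properties.
\begin{enumerate}
\item[(M1)] If $\Gamma$ is simple, then $|E(\Gamma)|\le\alpha|V(\Gamma)|$~\cite{Tho01}. Since this holds for all subgraphs, $\Gamma$ has an orientation with out-degrees at most $\alpha$.
\item[(M2)] If $\Gamma$ is simple and has minimum degree at least $3$, then it has a cycle with at most $g$ edges~\cite{Tho83}.
\item[(M3)] If $\Gamma$ is simple and has $m\ge2$ vertices and maximum degree $\Delta$, then it has a cut of $O(\sqrt{\Delta m})$ edges with at least $m/3$ vertices on each side~\cite{CS22}.
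\item[(M4)] For all edge lengths and all $R>0$, there is a random partition of $V(\Gamma)$ into clusters such that vertices in one cluster are within distance $R$ in $\Gamma$, and each edge $e$ joins different clusters with probability at most $\gamma w(e)/R$~\cite{KPR93,FT03}. By passing to components, we may assume that the clusters induce connected subgraphs.
\end{enumerate}

\paragraph{Aggregation}
We treat both vertices and edges as processors. In an \emph{aggregation round}, a subset of the edges is marked. Each component of the marked subgraph computes the minimum or the sum of $O(\log n)$-bit values supplied by its vertices and incident edges, all of which learn the result. This is a special case of the minor-aggregation model~\cite{ZGYHS22,GZ22}. An aggregation round takes $\tO(D)$ \congest{} rounds in a $K_h$-minor-free network~\cite{GH21,GZ22}. On a \pram{} it takes $\tO(n)$ work and polylogarithmic depth. Minimum spanning forests, and subtree sums and ancestor sums in forests, take $\log^{O(1)}n$ aggregation rounds~\cite{GZ22}.

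An aggregation round on a minor of $G$ is also one on $G$, provided that each edge of $G$ knows whether it is contracted, deleted, or kept. If disjoint connected vertex sets are each incident to at most $s$ edges, then each set can list these edges by $O(s)$ minimum computations. In this way its leader receives $O(\log n)$ bits from each of these edges and can answer each of them. We call this \emph{gathering}.

\begin{definition}[Reduction]
A \emph{reduction} of a connected graph $\Gamma$ consists of a set $F\subseteq E(\Gamma)$, a nonempty set $Y\subseteq V(\Gamma/F)$, and a partition of the edges of $\Gamma/F$ into connected subgraphs, called \emph{gadgets}. Each gadget must contain one or two vertices of $Y$, called its \emph{terminals}, and each vertex outside $Y$ must lie in exactly one gadget. The \emph{price} of the reduction is $w(F)$.

The \emph{reduced graph} $\Gamma^*$ has vertex set $Y$. For each gadget $J$ with two terminals $u\ne v$, it has an edge $e_J=uv$ of length $\dist_J(u,v)$.
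\end{definition}

The graph $\Gamma^*$ is connected and has positive integer lengths. It is a minor of $\Gamma$: contract $F$, contract all but one edge of a shortest path between the terminals of each two-terminal gadget, and delete everything else.

\paragraph{Cycle Spaces}
An edge set is \emph{even} if every vertex has even degree in it. The even edge sets of $\Gamma$ form the cycle space $Z(\Gamma)$ over $\mathbb F_2$. For connected $\Gamma$, its dimension is $\nu(\Gamma)=|E(\Gamma)|-|V(\Gamma)|+1$. The map $z\mapsto z\setminus F$ is a linear surjection from $Z(\Gamma)$ onto $Z(\Gamma/F)$.

For a reduction, define the \emph{projection} $\pi\colon Z(\Gamma)\to Z(\Gamma^*)$ by
\[
\pi(z)=\{e_J : z\cap E(J)\text{ is not even in }J\}.
\]
Only terminals can have odd degree in $z\cap E(J)$, so either this set is even, or $J$ has two terminals and both have odd degree. It follows that $\pi$ is well defined and linear. In the second case $z\cap E(J)$ contains a path between the terminals, so $w(\pi(z))\le w(z)$. The map $\pi$ is surjective, as we can replace each edge $e_J$ by a path in $J$ and lift the result from $Z(\Gamma/F)$ to $Z(\Gamma)$.

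Suppose that the edges of a connected graph $\Gamma$ are partitioned into connected subgraphs $A$, called \emph{parts}. The \emph{incidence graph} $I$ has a node for each part and each vertex, and joins each part to its vertices. Counting the nodes and edges of $I$ gives
\begin{equation}\label{eq:incidence}
\nu(\Gamma)=\nu(I)+\sum_A\nu(A).
\end{equation}
In other words, $\bigoplus_A Z(A)$ has codimension $\nu(I)$ in $Z(\Gamma)$.

\subsection{Existence of a Short Cycle Basis}

\begin{lemma}\label{lem:basis}
If $H$ is $K_h$-minor-free, then $Z(H)$ has a basis of cycles whose lengths sum to at most $g\cdot w(H)$.
\end{lemma}
\begin{proof}
We use induction on the number of edges, and we may assume that $H$ has a cycle. Repeatedly remove vertices of degree at most $1$. What remains is a subdivision of a graph $H^\circ$ in which every component is a single loop or has minimum degree at least $3$. Either $H^\circ$ has a loop or parallel edges, or (M2) applies. In all cases $H^\circ$ has a cycle with at most $g$ edges.

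The corresponding cycle $C$ of $H$ consists of at most $g$ subdivided edges, and the longest of them, $Q$, satisfies $w(C)\le g\cdot w(Q)$. An even edge set contains all of $Q$ or none of it. So $C$ together with a basis of $Z(H-E(Q))$ is a basis of $Z(H)$, and the induction hypothesis finishes the proof.
\end{proof}

\subsection{Dividing the Graph into Small Pieces}

Let $X\subseteq V(\Gamma)$. An \emph{$X$-piece} is either a single edge with both ends in $X$, or a component of $\Gamma-X$ together with its incident edges and their ends. The $X$-pieces partition $E(\Gamma)$, and they meet only in $X$.

\begin{lemma}\label{lem:division}
For $0<\eta<1/2$ there is a number $s=\eta^{-O(1)}$ with the following property. Given a connected minor $\Gamma$ of $G$ with $N\ge1$ edges, we can find w.h.p., in $\poly(1/\eta,\log n)$ aggregation rounds, a set $X$ with $|X|\le\eta N$ such that every $X$-piece has at most $s$ edges.
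\end{lemma}
\begin{proof}
Let $\Delta=\lceil4/\eta\rceil$. Put the vertices of degree above $\Delta$ into $X$ and remove them. There are at most $\eta N/2$ of these, and at most $2N$ vertices remain.

Let $q$ be a parameter. In what remains, edge multiplicities are at most $\Delta$. By (M3), a set of $m$ vertices therefore has a balanced cut with $O(\Delta^{3/2}\sqrt m)$ edges, which is $O(\Delta^{3/2}/\sqrt m)$ per vertex. Under recursion the sizes decrease geometrically. So any vertex set can be split into connected sets of size at most $q$ by cutting $O(\Delta^{3/2}/\sqrt q)$ edges per vertex.

We maintain a partition into connected clusters of size at most $q$, starting with singletons. In one iteration, each cluster that has a neighbor selects the neighboring cluster with which it shares the most edges. Every cluster flips a coin, and a cluster with tails joins its selected neighbor if that neighbor has heads. A merged cluster has at most $q(1+\Delta q)$ vertices. We gather it and split it as above.

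Suppose that $M$ edges join different clusters before the iteration. By the orientation in (M1), applied to the simple graph of clusters, the numbers of edges that clusters share with their selected neighbors sum to at least $M/\alpha$. Hence merging removes at least $M/(4\alpha)$ inter-cluster edges in expectation. After $t$ iterations, the expected number of inter-cluster edges is at most
\[
\Bigl(1-\frac1{4\alpha}\Bigr)^{t}N+O\bigl(\alpha\Delta^{3/2}N/\sqrt q\bigr).
\]
This is at most $\eta N/4$ for some $t=O(\log(1/\eta))$ and $q=O(\Delta^3/\eta^2)$. With probability at least $1/2$, at most $\eta N/2$ such edges remain. We count them and start over if there are more, so $O(\log n)$ trials suffice w.h.p. Finally, we add one end of each inter-cluster edge to $X$. Every $X$-piece now has at most $s=\Delta q$ edges.
\end{proof}

\subsection{Reducing One Piece}

Fix $0<\delta<1$ and a scale $\rho>0$. We call a cycle or an even edge set \emph{short} if its length is at most $\rho$. For a connected graph $P$, let $S(P)\subseteq Z(P)$ be the span of the short cycles, and let $b(P)$ be its codimension. Let $\mu(P)$ be the minimum total length of a set of short cycles that spans $S(P)$.

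\begin{lemma}\label{lem:piece}
Let $P$ be connected and $K_h$-minor-free, let $\emptyset\ne B\subseteq V(P)$, and let $t=b(P)+|B|-1$. Then $P$ has a reduction in which $Y$ contains the image of $B$ and
\begin{enumerate}
\item[(i)] at most $3t$ gadgets have two terminals;
\item[(ii)] the price is at most $\delta\mu(P)+4\gamma\rho t/\delta$;
\item[(iii)] every element of $S(P)$ meets every gadget in an even edge set of that gadget.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal D$ be a set of short cycles attaining $\mu(P)$, and apply (M4) with $R=\gamma\rho/\delta$. A cycle of $\mathcal D$ meets more than one cluster with probability at most $\gamma\rho/R=\delta$. We can thus fix a partition for which the union $F_1$ of all such cycles has $w(F_1)\le\delta\mu(P)$. Let $P_1=P/F_1$, and let $B_1$ be the image of $B$.

Partition the edges of $P_1$ into parts as follows. The remaining edges inside a cluster, if there are any, form one part. It is connected because the cluster is connected. Each remaining edge between clusters forms a part of its own. Let $I$ be the incidence graph. The image of a cycle of $\mathcal D$ is empty or is an even edge set within one part. So the surjection $Z(P)\to Z(P_1)$ maps $S(P)$ into $\bigoplus_AZ(A)$, and~\eqref{eq:incidence} gives $\nu(I)\le b(P)$.

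\paragraph{The Core}
Repeatedly delete leaves of $I$ that are not in $B_1$, and call the result the \emph{core}. The deleted nodes form trees, each attached to the core by one edge. A \emph{branch node} is a node of degree at least $3$ in the core. It is either a vertex or a part. If the core has an edge, then the sum of $\deg(a)-2$ over its nodes $a$ is $2\nu(I)-2$, and all its leaves are in $B_1$. Hence, with degrees taken in the core,
\begin{equation}\label{eq:branch}
\sum_{a\text{ branch node}}(\deg(a)-2)\le2t .
\end{equation}
This also holds if the core is a single node. In particular there are at most $2t$ branch nodes. The core is a subdivision of a connected graph whose nodes are the branch nodes and the nodes of $B_1$. That graph has at most $\nu(I)+(2t+|B|)-1\le3t$ edges. We call the corresponding subdivided edges \emph{threads}.

Let $Y_1\subseteq V(P_1)$ consist of $B_1$, the branch vertices, and the core neighbors of the branch parts. A component of $I-Y_1$ is of one of three kinds.
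\begin{itemize}
\item It avoids the core. Then it has exactly one neighbor in $Y_1$.
\item It meets the core in a path of nodes of degree $2$. Then it has one or two neighbors in $Y_1$. An inner node of a thread belongs to $Y_1$ only if it is next to an end of the thread that is a branch part. So each thread gives at most one such component, and there are at most $3t$ of them.
\item It meets the core in a single branch part $A$. Then its neighbors in $Y_1$ are the core neighbors of $A$.
\end{itemize}
The union of the parts in a component is a connected subgraph of $P_1$, which we call a \emph{block}. The blocks partition the edges of $P_1$, and each vertex outside $Y_1$ lies in exactly one block.

\paragraph{Removing the Branch Parts}
A branch part $A$ has at least three vertices, so it comes from a cluster, and its vertices are within distance $R$ of each other in $P_1$. Join one of its core neighbors to each of the others by a shortest path of $P_1$. This takes $\deg(A)-1\le2(\deg(A)-2)$ paths. Let $F_2$ be the union of these paths over all branch parts. By~\eqref{eq:branch}, $w(F_2)\le4tR$.

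Let $F=F_1\cup F_2$, let $Y$ be the image of $Y_1$ in $P/F$, and let the gadgets be the images of the blocks that still have an edge. Every path in $F_2$ ends in $Y_1$. If such a path visits a vertex of a block, then it connects this vertex to a vertex of $Y_1$ in the same block. Therefore the terminals of a gadget are exactly the images of the vertices of $Y_1$ in its block, and every other vertex lies in one gadget only. For a block of the third kind these images coincide. So we have a reduction that satisfies (i) and (ii). The image of each cycle of $\mathcal D$ is empty or is an even edge set within one gadget, and (iii) follows by linearity.
\end{proof}

\subsection{Reducing the Graph at One Scale}

Let $\Gamma$ be a connected minor of $G$, and let $X\ne\emptyset$ be such that every $X$-piece has at most $s$ edges. A \emph{link} is a path of length at most $\rho$ that lies in one $X$-piece and has both ends in $X$. A \emph{step at scale $\rho$} has two stages.

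\begin{enumerate}
\item Start with $F_0=\emptyset$. Call a component of $(V(\Gamma),F_0)$ a \emph{hub} if it meets $X$. A hub is \emph{open} if some link joins it to another hub. While there are open hubs, each of them selects one such link, and all selected links are added to $F_0$.
\item In $\Gamma'=\Gamma/F_0$, consider the images $P$ of the $X$-pieces that still have an edge. They are connected, they partition the edges, and they meet only in hubs. Let $B_P\ne\emptyset$ be the set of hubs in $P$. The leader of the piece finds a reduction of $P$ as in Lemma~\ref{lem:piece}, with $B=B_P$, by exhaustive search.
\end{enumerate}

We contract $F_0$ and the edge sets chosen by all the leaders, and we take the union of their sets $Y$ and of their gadgets. Contractions in one piece affect another piece only by identifying some of its hubs, which are in $Y$. This can only identify the two terminals of a gadget. So the step is a reduction of $\Gamma$, and its gadgets have at most $s$ edges.

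In each iteration of Stage~1, every open hub merges with another open hub, and every new open hub contains an old one. The number of open hubs therefore at least halves. So there are $O(\log n)$ iterations, at most $2|X|$ links are selected, and $w(F_0)\le2\rho|X|$. To implement an iteration, we gather each piece together with the names of the hubs that contain its vertices in $X$. The leader proposes a link to each of these hubs for which one exists, and each hub takes the proposal with the smallest identifier. A piece consisting of one edge is handled by that edge. The whole step takes $\poly(s,\log n)$ aggregation rounds.

\begin{lemma}\label{lem:step}
Suppose that $Z(\Gamma)$ is spanned by some short even edge sets of total length at most $\mu$ together with at most $\beta$ further elements. Then a step at scale $\rho$ has the following properties.
\begin{enumerate}
\item[(i)] The reduced graph has at most $3(\beta+|X|)$ edges.
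\item[(ii)] The price is at most $\delta\mu+(6\gamma/\delta)\,\rho\,(\beta+|X|)$.
\item[(iii)] Every short even edge set $z$ has $\pi(z)=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be a short even edge set. In its intersection with an $X$-piece, only vertices of $X$ can have odd degree. This intersection thus decomposes into cycles and links. The two ends of a link lie in the same hub, so $z\cap E(P)$ is even in every piece $P$ of $\Gamma'$. Hence $z\setminus F_0$ is an edge-disjoint union of short cycles, each inside one piece. Lemma~\ref{lem:piece}(iii) now gives (iii).

Apply this decomposition to the given short generators. We obtain short cycles inside the pieces that have total length at most $\mu$ and span a subspace $U\subseteq\bigoplus_PS(P)$. The codimension of $U$ in $Z(\Gamma')$ is at most $\beta$. This has two consequences.

First, at most $\beta$ further short cycles are needed to span $\bigoplus_PS(P)$, so
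\begin{equation}\label{eq:mu}
\sum_P\mu(P)\le\mu+\rho\beta .
\end{equation}

Second, let $I_0$ be the incidence graph of the pieces of $\Gamma'$. By~\eqref{eq:incidence}, the codimension of $\bigoplus_PS(P)$ in $Z(\Gamma')$ is $\nu(I_0)+\sum_Pb(P)$, so this number is at most $\beta$. There are at most $|X|$ hubs, and every other vertex lies in exactly one piece. Hence $\nu(I_0)\ge\sum_P(|B_P|-1)-|X|+1$, and
\begin{equation}\label{eq:t}
\sum_P\bigl(b(P)+|B_P|-1\bigr)\le\beta+|X| .
\end{equation}

Lemma~\ref{lem:piece}(i) and~\eqref{eq:t} give (i). By Lemma~\ref{lem:piece}(ii), \eqref{eq:mu}, and~\eqref{eq:t}, the price is at most
\[
2\rho|X|+\delta(\mu+\rho\beta)+(4\gamma/\delta)\rho(\beta+|X|),
\]
which implies (ii).
\end{proof}

\subsection{Summary}

It remains to choose the scales.

\begin{theorem}\label{thm:reduction}
Let $H$ be a connected spanning subgraph of $G$, and let $0<\delta<1$. We can find w.h.p.\ a sequence of $O(\log n)$ reductions that turns $H$ into a single vertex and has the following properties.
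\begin{description}
\item[Gadget Size:] Every gadget has $2^{O(1/\delta^2)}$ edges and is gathered at a leader.
\item[Total Price:] The prices sum to at most $2g\delta\cdot w(H)$.
\item[Construction Time:] The algorithm takes $2^{O(1/\delta^2)}\log^{O(1)}n$ aggregation rounds.
\end{description}
\end{theorem}
\begin{proof}
Let $p=\lceil30\gamma/\delta^2\rceil$, $\Lambda=2^p$, and $\eta=1/(6\Lambda)$. Let $s=2^{O(1/\delta^2)}$ be given by Lemma~\ref{lem:division}. We run the following procedure once for each shift $j\in\{1,\dots,p\}$ and keep the run with the smallest total price.

Let $\Gamma_0=H$ and $\rho_i=2^{j-p}\Lambda^i$ for $i\ge0$. Let $N_i$ be the number of edges of $\Gamma_i$. If $N_i\le s$, we gather $\Gamma_i$ and finish by treating it as one gadget with one terminal, at price $0$. Otherwise Lemma~\ref{lem:division} gives a set $X_i$ with $|X_i|\le\eta N_i$, which is nonempty because $N_i>s$. A step at scale $\rho_i$ then gives $\Gamma_{i+1}$.

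For the analysis, fix a basis $\mathcal C$ of $Z(H)$ from Lemma~\ref{lem:basis}, of total length $M\le g\cdot w(H)$. Let $\beta(\rho)$ be the number of its cycles that are longer than $\rho$. Let $\mu_i$ be the total length of its cycles whose length is in $(\rho_{i-1},\rho_i]$, where we put $\rho_{-1}=0$. Projections are surjective and do not increase lengths. So the images of the cycles of $\mathcal C$ span $Z(\Gamma_i)$. By Lemma~\ref{lem:step}(iii), the image of a cycle of length at most $\rho_{i-1}$ is empty. Thus Lemma~\ref{lem:step} applies to step $i$ with $\mu=\mu_i$ and $\beta=\beta(\rho_i)$.

After $O(\log n)$ steps we have $\rho_i\ge w(H)$. From then on $\beta(\rho_i)=0$ and $N_{i+1}\le3\eta N_i\le N_i/2$. So each run has $O(\log n)$ steps, which gives the time bound.

Let $a_i=\rho_i|X_i|$ and $b_i=\rho_i\beta(\rho_i)$. Since $\rho_0\le1$ and $N_0\le w(H)$, we have $a_0\le w(H)/(6\Lambda)$. By Lemma~\ref{lem:step}(i),
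\[
a_{i+1}\le\Lambda\rho_i\cdot\eta\cdot3\bigl(\beta(\rho_i)+|X_i|\bigr)=\frac{a_i+b_i}2 .
\]
Hence $\sum_ia_i\le2a_0+\sum_ib_i$. By Lemma~\ref{lem:step}(ii), the total price of the run is at most
\[
\delta\sum_i\mu_i+\frac{6\gamma}{\delta}\sum_i(a_i+b_i)
\le\delta M+\frac{6\gamma}{\delta}\Bigl(\frac{w(H)}{3\Lambda}+2\sum_ib_i\Bigr).
\]
Each power of two is a scale for at most one shift, and
\[
\sum_{m\in\mathbb Z}2^m\beta(2^m)=\sum_{C\in\mathcal C}\ \sum_{m:\,2^m<w(C)}2^m\le2M .
\]
So some shift has $\sum_ib_i\le2M/p$. For this shift, the total price is at most
\[
g\cdot w(H)\Bigl(\delta+\frac{30\gamma}{\delta p}\Bigr)\le2g\delta\cdot w(H).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

We treat TSP and $k$-ECSM together, with $k=2$ for TSP. A \emph{labeling} of a graph assigns a value $x(e)\in\{0,\dots,k\}$ to each edge. A \emph{cut} is a partition of the vertices into two nonempty sides, and its \emph{value} is the sum of the labels of the crossing edges. A cut is \emph{good} if its value is at least $k$ and, in the case of TSP, even. A labeling is \emph{feasible} if all cuts are good. The feasible labelings of $G$ are exactly the solutions of the problem.

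\subsection{Cost Tables}

We allow each edge $e$ to have a table of costs $c_e(0),\dots,c_e(k)$, and a labeling $x$ then costs $\sum_ec_e(x(e))$. The table is \emph{smooth} if any two of its entries differ by at most $k\cdot w(e)$. The edges of $G$ have the smooth tables $c_e(a)=a\cdot w(e)$. We write $\OPT(\Gamma)$ for the minimum cost of a feasible labeling of $\Gamma$.

Consider a reduction of a graph $\Gamma$ with smooth tables. A cut of a gadget is \emph{separating} if it has a terminal on each side. A labeling of a two-terminal gadget $J$ has \emph{type} $a\in\{0,\dots,k\}$ if
\begin{itemize}
\item every non-separating cut of $J$ is good, and
\item every separating cut has value at least $a$ and, in the case of TSP, congruent to $a$ modulo $2$.
\end{itemize}
A labeling may have several types. In the reduced graph, let $c_{e_J}(a)$ be the minimum cost of a labeling of $J$ of type $a$.

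\begin{lemma}\label{lem:smooth}
The table of $e_J$ is well defined and smooth.
\end{lemma}
\begin{proof}
The constant labeling $k$ has type $0$. Let $y$ be a cheapest labeling among those that have a type, and let $Q$ be a shortest path between the terminals of $J$. It suffices to show that every type can be reached from $y$ by relabeling $Q$, because this raises the cost by at most $k\cdot w(Q)=k\cdot w(e_J)$.

For $k$-ECSM, give every edge of $Q$ the label $k$. The result has all types.

For TSP, give the edges of $Q$ labels in $\{1,2\}$, either keeping all their parities or reversing all of them. Every cut now has positive value. Non-separating cuts keep their parity, since $Q$ crosses them an even number of times. Separating cuts are all odd under one of the two choices and all even under the other. The first choice has type $1$, and the second has types $0$ and $2$.
\end{proof}

\begin{lemma}\label{lem:lift}
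A feasible labeling of $\Gamma^*$ of cost $\OPT(\Gamma^*)+\xi$ can be lifted to a feasible labeling of $\Gamma$ of cost at most $\OPT(\Gamma)+\xi+k\cdot w(F)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the sum of $\min_ac_e(a)$ over $e\in F$, plus the sum of $\OPT(J)$ over the one-terminal gadgets $J$.

We first show that $\OPT(\Gamma^*)+\sigma\le\OPT(\Gamma)$. An optimal labeling $x$ of $\Gamma$ restricts to a feasible labeling of $\Gamma/F$. A non-separating cut of a gadget has a side without terminals. This side defines a cut of $\Gamma/F$ with the same edges, so the cut is good. In particular $x$ is feasible on every one-terminal gadget.

For a two-terminal gadget $J$, let $\lambda_J$ be the minimum value of a separating cut. Put $x^*(e_J)=\min\{\lambda_J,k\}$, except that for TSP we put $x^*(e_J)=1$ if $\lambda_J$ is odd. For TSP the non-terminals have even degree, so all separating cuts of $J$ have the same parity. Hence $x$ has type $x^*(e_J)$ on $J$ in both problems. Every cut of $\Gamma^*$ extends to a cut of $\Gamma/F$ whose value is the sum of $\lambda_J$ over the crossing edges $e_J$. The latter cut is good, and therefore so is the former under $x^*$. Thus $x^*$ is feasible, and its cost plus $\sigma$ is at most the cost of $x$.

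Now let $x^*$ be any feasible labeling of $\Gamma^*$. Label each two-terminal gadget $J$ optimally with type $x^*(e_J)$, and label each one-terminal gadget optimally. A cut of $\Gamma/F$ that splits $Y$ has at least the value of the corresponding cut of $\Gamma^*$. Any other cut induces a non-separating cut of some gadget. So every cut has value at least $k$. For TSP, the non-terminals have even degree, and the degree of a vertex of $Y$ has the same parity as under $x^*$. The labeling of $\Gamma/F$ is therefore feasible.

It remains to label $F$. For $k$-ECSM, give each edge of $F$ the label $k$. For TSP, call a vertex of $\Gamma$ \emph{odd} if it has odd degree under the labels chosen so far. Each component of $(V(\Gamma),F)$ has an even number of odd vertices. Take a rooted spanning forest of $F$. Give a forest edge the label $1$ if the subtree below it has an odd number of odd vertices, and give all other edges of $F$ the label $2$. Now all degrees are even. In both problems, every cut of $\Gamma$ crosses $F$ or is a cut of $\Gamma/F$, so the labeling is feasible. By smoothness, its cost exceeds that of $x^*$ by at most $\sigma+k\cdot w(F)$.
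\end{proof}

\subsection{Traveling Salesman and Edge Connectivity}

\begin{proof}[Proof of Theorems~\ref{thm:tsp}, \ref{thm:ecsm}, and~\ref{thm:pram}]
Use Theorem~\ref{thm:spanner} to find a $(1+\eps/2)$-spanner $H$ of lightness at most $L=O(\eps^{-4}\log(2/\eps))$. Every solution contains a spanning tree, so $w(H)\le L\cdot\OPT(G)$.

Take an optimal solution in $G$ and replace each copy of an edge by a shortest path in $H$. No cut loses value or changes parity. Multiplicities above $k$ can then be lowered to $k$, or for TSP to the value in $\{1,2\}$ of the same parity. Hence $\OPT(H)\le(1+\eps/2)\OPT(G)$.

Apply Theorem~\ref{thm:reduction} to $H$ with $\delta=\eps/(4gkL)$. Going forward through the reductions, the leaders compute the tables of the new edges by exhaustive search. The tables are smooth by Lemma~\ref{lem:smooth}. Each has $k+1$ entries of size at most $k\cdot w(H)$, so it fits in $O(\log n)$ bits. The last graph is a single vertex, whose empty labeling is optimal. Going backward, we lift it by Lemma~\ref{lem:lift}. Each lift needs one gathering, one spanning forest, and one subtree sum. The result is a feasible labeling of $H$ of cost at most
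\[
\OPT(H)+k\cdot2g\delta\cdot w(H)\le(1+\eps)\OPT(G).
\]

After the spanner has been found, the algorithm uses $2^{O(1/\delta^2)}\log^{O(1)}n$ aggregation rounds, and $1/\delta=\poly(1/\eps)$. This proves Theorems~\ref{thm:tsp} and~\ref{thm:ecsm}. Every exhaustive search is on a graph whose size is bounded in terms of $\eps$, $h$, and $k$, which gives the bounds of Theorem~\ref{thm:pram}. On a \pram, the closed walk is obtained by the Euler tour algorithm of Atallah and Vishkin~\cite{AV84}, which has near-linear work and polylogarithmic depth.
\end{proof}

\section{Light Spanners}\label{sec:spanner}

In this section we prove Theorem~\ref{thm:spanner}. We assume $\eps\le1/10$ and obtain stretch $1+5\eps$, which suffices after rescaling $\eps$. Distances and balls refer to $G$ unless stated otherwise, and $T$ is a minimum spanning tree of $G$.

\subsection{Preliminaries}

\paragraph{Greedy Spanners}
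The greedy $(1+\eps)$-spanner scans the edges in order of nondecreasing weight. It keeps an edge $e$ unless the edges already kept join its ends by a path of length at most $(1+\eps)w(e)$. We use the following result only in the analysis.

\begin{theorem}[\cite{BLW17,FS16}]\label{thm:greedy}
The greedy $(1+\eps)$-spanner of a connected $K_h$-minor-free graph has lightness $O(\eps^{-3}\log(1/\eps))$.
\end{theorem}

\paragraph{Shortest Path Forests}
Let $H$ be a connected spanning subgraph of $G$, and let $\emptyset\ne S\subseteq V$. A \emph{$\lambda$-forest from $S$ in $H$} is a spanning forest of $H$ with root set $S$ in which the tree distance $\td(v)$ from each vertex $v$ to its root satisfies $\td(v)\le\lambda\cdot\dist_H(v,S)$.

\begin{theorem}[\cite{RGHZL22}]\label{thm:sssp}
For $0<\zeta\le1$, a $(1+\zeta)$-forest from $S$ in a $K_h$-minor-free network $G$ can be computed in $\poly(1/\zeta)\cdot\tO(D)$ \congest{} rounds, or with $\poly(1/\zeta)\cdot\tO(n)$ work and $\poly(1/\zeta,\log n)$ depth.
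\end{theorem}

To compute a forest in $H$, we give the edges outside $H$ a large enough polynomial weight. By aggregation and ancestor sums, each vertex $v$ learns its root and $\td(v)$.

\paragraph{Nets}
We need nets whose covering radius is within a constant factor of their separation. Nets were constructed in~\cite{EFN20} by other means. The first stage below uses doubling probabilities, as in~\cite{AABHBB11}. Whenever a random source set is empty, we skip the corresponding forest computation.

\begin{lemma}\label{lem:net}
Let $r>0$. Using $\log^{O(1)}n$ aggregation rounds and $2$-forests in $G$, we can w.h.p.\ partition $V$ into connected \emph{cells}, each containing a \emph{center}, such that distinct centers are at distance more than $r$ and each vertex is within distance $20r$ of its center.
\end{lemma}
\begin{proof}
We first find a set $S$ that is sparse up to a logarithmic factor. Initially all vertices are uncovered. In phase $j=0,\dots,\lceil\log_2n\rceil$, add each uncovered vertex to $S$ with probability $p_j=\min\{1,2^j/n\}$. Then compute a $2$-forest from $S$ and cover all vertices with $\td(v)\le8r$. At the end, every vertex is within distance $8r$ of $S$.

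Fix a ball of radius $2r$. Once one of its vertices is added to $S$, the whole ball is covered. So all its vertices in $S$ are added in one phase $j$. Let $m_i$ be the number of its uncovered vertices at the start of phase $i$. If $j>0$, then none of them was added in phase $j-1$, so w.h.p.\ $m_{j-1}p_{j-1}=O(\log n)$. Since $m_jp_j\le2m_{j-1}p_{j-1}$ and $m_0p_0\le1$, a Chernoff bound shows that w.h.p.\ every such ball has at most $t=\Theta(\log n)$ vertices of $S$.

Next we choose the set $Y\subseteq S$ of centers. Initially $Y$ is empty and all vertices of $S$ are live. Repeat the following $O(\log^2n)$ times. Activate each live vertex with probability $1/t$ and compute a $2$-forest from the active vertices. An active vertex \emph{withdraws} if some edge $ab$ joins its tree to another tree and
\[
\td(a)+w(ab)+\td(b)\le2r .
\]
The other active vertices join $Y$. Then compute a $2$-forest from $Y$. The vertices of $S$ with $\td(v)\le2r$ in this forest cease to be live.

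Suppose that active vertices $u\ne u'$ are within distance $r$. On a shortest path from $u$ to $u'$, the first edge $ab$ that leaves the tree of $u$ satisfies $\td(a)+w(ab)+\td(b)\le2\dist(u,u')$. So $u$ withdraws. Also, live vertices are at distance more than $r$ from the earlier centers. Hence distinct centers are at distance more than $r$.

Conversely, a vertex withdraws only if another active vertex is within distance $2r$. So a live vertex joins $Y$ with probability $\Omega(1/t)$ in each repetition, and w.h.p.\ no vertex is live at the end. Then every vertex of $G$ is within distance $10r$ of $Y$. The cells are the trees of a $2$-forest from $Y$.
\end{proof}

\subsection{The Algorithm}

Let $\kappa=\lceil25600/\eps\rceil$. Start with $H=T$. For $\ell=1,2,4,\dots$, process the class $E_\ell$ of edges with $\ell/2<w(e)\le\ell$ as follows. We write $H_\ell$ for the graph $H$ just before this class is processed.

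\begin{enumerate}
\item \textbf{Cells.} Apply Lemma~\ref{lem:net} with $r=\eps\ell/200$.
\item \textbf{Candidates.} For each pair of distinct cells joined by an edge of $E_\ell$, select a lightest such edge as a \emph{candidate}.
\item \textbf{Tests.} Repeat the following $O(\kappa\log n)$ times. Sample each center with probability $1/\kappa$, and compute a $(1+\eps)$-forest from the sampled centers in $H_\ell$. Discard a candidate $e=uv$ if $u$ and $v$ have the same root and $\td(u)+\td(v)\le(1+3\eps)w(e)$.
\item \textbf{Insertion.} Add the remaining candidates to $H$.
\end{enumerate}

\subsection{The Analysis}

\begin{lemma}\label{lem:stretch}
After class $E_\ell$ is processed, every edge $e=uv$ with $w(e)\le\ell$ satisfies $\dist_H(u,v)\le(1+5\eps)w(e)$.
\end{lemma}
\begin{proof}
We use induction on the classes. A path of length at most $\ell/2$ uses only edges of earlier classes, so
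\begin{equation}\label{eq:small}
\dist_{H_\ell}(a,b)\le2\dist(a,b)\qquad\text{whenever }\dist(a,b)\le\ell/2 .
\end{equation}
Let $e=uv\in E_\ell$. By~\eqref{eq:small}, two vertices of one cell are within distance $80r\le0.8\eps\,w(e)$ in $H_\ell$. This settles the case that $u$ and $v$ are in the same cell. Otherwise, let $e'$ be the candidate for their two cells, so that $w(e')\le w(e)$. Whether $e'$ is added or discarded, $H$ joins its ends by a path of length at most $(1+3\eps)w(e')$. Hence $\dist_H(u,v)\le(1+3\eps+1.6\eps)w(e)$.
\end{proof}

A vertex is \emph{crowded} in class $E_\ell$ if more than $\kappa$ centers of that class lie within distance $3\ell$ of it. An edge of $H-E(T)$ is \emph{crowded} if both its ends are crowded in the class of the edge. Otherwise it is \emph{uncrowded}.

\begin{lemma}\label{lem:uncrowded}
With high probability, the uncrowded edges have total weight $O(\eps^{-4}\log(1/\eps))\cdot w(T)$.
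\end{lemma}
\begin{proof}
Let $e=uv\in E_\ell$ be a candidate such that $u$ is not crowded, and suppose that $\dist_{H_\ell}(u,v)\le(1+\eps)w(e)$. Let $y$ be the center of $u$. With probability $\Omega(1/\kappa)$, a test samples $y$ and no other center within distance $3\ell$ of $u$. So w.h.p.\ some test does. By~\eqref{eq:small}, $\dist_{H_\ell}(y,u)\le40r\le0.4\eps\,w(e)$, and in that test
\[
\td(u)+\td(v)\le(1+\eps)(1+1.8\eps)w(e)\le(1+3\eps)w(e).
\]
In particular, the roots of $u$ and $v$ are both within distance $2.3\ell$ of $u$. So both roots equal $y$, and $e$ is discarded. Thus, w.h.p., every uncrowded edge $e=uv\in E_\ell$ satisfies
\begin{equation}\label{eq:needed}
\dist_{H_\ell}(u,v)>(1+\eps)w(e).
\end{equation}

For distinct uncrowded edges $e$ and $f$ of the same class, draw an arc from $e$ to $f$ if $f$ lies on a path of $G$ of length at most $(1+\eps)w(e)$ between the ends of $e$. In that case, the centers of both ends of $f$ are within distance $3\ell$ of each end of $e$. One end of $e$ is not crowded, so all such edges $f$ run between at most $\kappa$ cells. The candidates form a simple graph on the cells, and this graph is a minor of $G$. By (M1), $e$ has out-degree at most $\alpha\kappa$. We can therefore color the uncrowded edges with $2\alpha\kappa+1$ colors so that no arc joins two edges of the same color.

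Let $A$ be the set of edges of one color, over all classes, and run the greedy algorithm on $T\cup A$. Suppose that it rejects an edge $e\in A\cap E_\ell$. The path responsible for this has no edge heavier than $e$, and by the coloring it has no edge of $A\cap E_\ell$. So it lies in $H_\ell$, which contradicts~\eqref{eq:needed}. Hence the greedy spanner contains $A$. Since $T$ is a minimum spanning tree of $T\cup A$, Theorem~\ref{thm:greedy} gives $w(A)=O(\eps^{-3}\log(1/\eps))\cdot w(T)$. There are $O(1/\eps)$ colors.
\end{proof}

\begin{lemma}\label{lem:crowded}
The crowded edges have total weight $O(\eps^{-1}\log(1/\eps))\cdot w(T)$.
\end{lemma}
\begin{proof}
Regard $G$ as a continuous metric space in which each edge $e$ is a segment of length $w(e)$. Then $T$ is a connected subset of this space. For $a>0$, let $\Psi(a)$ be the infimum of $\sum_U\diam(U)$ over all finite covers of $T$ by sets $U$ of diameter at most $a$. The function $\Psi$ is nonincreasing. Cutting the edges of $T$ into short segments shows that $0\le\Psi(a)\le w(T)$.

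Fix a class $E_\ell$ that has a crowded vertex. Let $Q$ be a maximal set of crowded vertices at pairwise distance more than $6\ell$. Let $Y_\ell$ be the set of centers within distance $7\ell$ of $Q$. The balls of radius $3\ell$ around the vertices of $Q$ are disjoint, so $|Y_\ell|\ge\kappa|Q|$. By the maximality of $Q$, the center of every crowded vertex is in $Y_\ell$. By (M1), the crowded edges of this class thus weigh at most $\alpha\ell|Y_\ell|$.

Take any finite cover of $T$ by sets of diameter at most $r/4$. For $y\in Y_\ell$, let $\mathcal U_y$ consist of the sets in the cover that meet the closed ball of radius $r/4$ around $y$. The tree $T$ connects $y$ to another center, so it has points at every distance in $[0,r/4]$ from $y$. The images of the sets in $\mathcal U_y$ under the $1$-Lipschitz map $\dist(y,\cdot)$ therefore cover $[0,r/4]$, and the diameters of these sets sum to at least $r/4$. Each set in $\mathcal U_y$ lies within distance $r/2$ of $y$. Hence the families $\mathcal U_y$ are disjoint, and all their sets lie within distance $8\ell$ of $Q$.

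Remove all these sets from the cover, and add the balls of radius $8\ell$ around the vertices of $Q$. This gives a cover of $T$ by sets of diameter at most $16\ell$. Since $\kappa\ge128\ell/r$,
\[
\Psi(r/4)-\Psi(16\ell)\ \ge\ \frac r4|Y_\ell|-16\ell|Q|\ \ge\ \frac r8|Y_\ell| .
\]
So the crowded edges of the class weigh $O(1/\eps)\cdot\bigl(\Psi(\eps\ell/800)-\Psi(16\ell)\bigr)$. As $\ell$ ranges over the powers of two, the intervals $[\eps\ell/800,16\ell]$ split into $O(\log(1/\eps))$ families of disjoint intervals. Within each family, the decreases of $\Psi$ sum to at most $w(T)$.
\end{proof}

\subsection{Implementation and Running Time}

There are $O(\log n)$ classes. For each class, Steps~1, 3, and~4 take $\poly(1/\eps,\log n)$ aggregation rounds and applications of Theorem~\ref{thm:sssp}.

For Step~2 we use the peeling method of Barenboim and Elkin~\cite{BE10} on the graph of cells and edges of $E_\ell$. In one phase, each remaining cell lists up to $4\alpha+1$ distinct remaining neighbors by repeated minimum computations. A cell with at most $4\alpha$ such neighbors selects the lightest edge to each of them, breaking ties by edge identifiers, and then leaves. By (M1), at least half of the remaining cells leave in each phase. So Step~2 takes $O(\log n)$ aggregation rounds.

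This gives the running times in Theorem~\ref{thm:spanner}. The stretch follows from Lemma~\ref{lem:stretch}, and the lightness follows from Lemmas~\ref{lem:uncrowded} and~\ref{lem:crowded}. \qed

\end{document}
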